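# Full regularity for the Stokes, Lamé, biharmonic and strain gradient systems on arbitrary convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded convex domain in every dimension, we prove $H^2$ regularity of the Dirichlet problem for the Stokes and Lamé systems, and $H^3$ regularity for the biharmonic equation and for strain gradient elasticity. The estimates are uniform up to the incompressible limit. This answers the open question of $H^2$ regularity for the no-slip Stokes problem on general convex domains. It also proves the fourth-order regularity hypotheses used in the parameter-robust error analysis of finite element methods for strain gradient elasticity, one of which was open even for convex polygons.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded convex domain. For $m\in\{1,2\}$ and $\theta\in[0,1]$ consider

$$
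(-\Delta)^{m-1}\big(-\Delta u-(1-\theta)\nabla p\big)=f,\qquad \operatorname{div}u=\theta p,
\tag{1.1}
$$

with $u\in H^m_0(\Omega)^n$, $p\in H^{m-1}_0(\Omega)$ and $\int_\Omega p=0$. Here $H^0_0=L^2$. The family contains the following problems.

| | $\theta=0$ | $\theta=\mu/(\lambda+2\mu)$ | $\theta=1$ |
|---|---|---|---|
| $m=1$ | Stokes | Lamé | Laplace |
| $m=2$ | fourth-order Stokes | principal part of strain gradient elasticity | biharmonic |

We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_j$ for the $H^j$ norm, and $\|\cdot\|_{-1}$ for the norm dual to $\|\nabla v\|$ on $C_c^\infty(\Omega)$.

**Theorem 1.** For every $f\in H^{1-m}(\Omega)^n$, problem (1.1) has a unique solution. It belongs to $H^{m+1}(\Omega)^n\times H^m(\Omega)$, and
$$\|\nabla^{m+1}u\|+\|\nabla^mp\|\le C\|f\|_{1-m}.$$
The constant depends only on $n$ and on an upper bound for the ratio of the diameter of $\Omega$ to its inradius. It is independent of $\theta$.

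Let $\sigma(u)=\mu(\nabla u+\nabla u^T)+\lambda(\operatorname{div}u)I$.

**Theorem 2.** Let $\mu>0$, $\lambda\ge0$, $0<\iota\le1$ and $f\in L^2(\Omega)^n$. Let $u\in H_0^2$ solve $-\operatorname{div}\big((I-\iota^2\Delta)\sigma(u)\big)=f$, and let $u_0\in H^1_0$ solve $-\operatorname{div}\sigma(u_0)=f$. Then, with $C=C(\Omega)$,
$$\mu\|u_0\|_2+\lambda\|\operatorname{div}u_0\|_1\le C\|f\|,$$
$$\mu\big(\|u-u_0\|_1+\iota\|u\|_2+\iota^2\|u\|_3\big)\le C\iota^{1/2}\|f\|,$$
$$\lambda\big(\|\operatorname{div}(u-u_0)\|+\iota\|\operatorname{div}u\|_1+\iota^2\|\operatorname{div}u\|_2\big)\le C\iota^{1/2}\|f\|.$$

### Previous results

For the Laplacian, Theorem 1 is Kadlec's theorem [Ka, Gr].

*Stokes and Lamé.* For the Stokes system, $H^2$ regularity is due to Kellogg and Osborn on convex polygons [KO] and to Dauge on convex polyhedra in $\mathbb R^3$ [Da]. For the Lamé system on such domains see [BS, BB, MR]. Tolksdorf [To] proved $H^2$ regularity on general convex domains under Neumann-type conditions; see also [MP]. He records the no-slip case as open, in his introduction and before his Problem 4.8.

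*Biharmonic equation.* $H^3$ regularity is known on convex polygons and polyhedra [Gr, KMR, MR]. On general convex domains, Mayboroda and Maz'ya proved boundedness of the Hessian [MM].

*Strain gradient elasticity.* Li, Ming and Wang [LMW] state $H^3$ regularity as a hypothesis. Chen, Huang and Huang [CHH] derive the last two estimates of Theorem 2 from two assumptions. These are the case $m=2$ of Theorem 1 for $\theta=0$ and for bounded $\lambda$. They prove the first on convex polygons and leave the second open even there. The same assumptions, or their consequences, are assumed in [HT, HT2, LTW].

### What is new

Theorem 1 covers all convex domains and all dimensions, uniformly in $\theta$. Together with Theorem 2, it proves Assumptions 2.1 and 2.2 of Huang and Tang [HT], their estimates (2.4)–(2.5), and their estimate (2.3) for $s=2$. Their error bounds with $s=2$, and the error bounds of [CHH], therefore need no regularity hypothesis on convex polytopes. We make no claim about the stronger hypothesis $s>2$ on $u_0$. Our constants come from a compactness argument and are not explicit.

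### Method

We argue by induction on $n$. Where some direction $e$ is almost tangent to the boundary, a directional form of Kadlec's identity makes all top-order derivatives containing $\partial_e$ small. The boundary terms without a sign are written as Jacobians of nonlinear Lipschitz functions of $\nabla^m u$ with small Lipschitz constant. The remaining derivatives are estimated on $(n-1)$-dimensional slices (§5).

The total Gauss curvature is bounded, so the balls with no such direction lie along boundedly many chains of concentric balls (§6). Along each chain we use a decay estimate (§4), which rests on a Liouville theorem for convex cones (§3).

The symmetrization in §3 adapts an idea of Kozlov, Maz'ya and Schwab for the Lamé and Stokes pencils; see [KMR]. Counting non-conical scales with a monotone quantity is borrowed from quantitative stratification [CN].

## 2. Notation and the a priori estimate

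For $L\ge1$, let $\mathcal G_L$ be the class of epigraphs $\Omega=\{x_n>\varphi(x')\}$ with $\varphi$ convex and $L$-Lipschitz. Until §7, $\Omega$ is such an epigraph. Put $\delta(x)=x_n-\varphi(x')$ and $\Omega_r=\Omega\cap B_r$. Let $\nu$ be the outer unit normal. Constants in $\lesssim$ may depend on $n$ and $L$, but never on $\theta$.

We use the following standard facts.

* **(H)** Hardy's inequality $\|v/\delta\|\le2\|\partial_nv\|$ holds on $H^1_0(\Omega)$. Hence $\|q\|_{-1}\le2\|\delta q\|$.
* **(B)** Let $U$ be bounded and convex, $j\in\{0,1\}$, and let $q\in H_0^j(U)$ have mean zero. There is $v\in H^{j+1}_0(U)^n$ with $\operatorname{div}v=q$ and $\|\nabla^{i+1}v\|\le C\|\nabla^iq\|$ for $0\le i\le j$. The constant depends only on $n$ and the diameter-to-inradius ratio (Bogovskiĭ; see [Ga, §III.3]).
* **(Z)** A function in $H^j(\mathbb R^n)$ that vanishes a.e. outside a convex open set $U$ lies in $H_0^j(U)$.
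* **(S)** For $\theta>0$, (1.1) is a strongly elliptic system for $u$. Its weak Dirichlet solutions with smooth data are smooth up to any smooth part of the boundary.

For a pair $(u,p)$ put
$$W=\Delta u+(1-\theta)\nabla p,\qquad h=\operatorname{div}u-\theta p,$$
$$a_m(u,p;v)=(\nabla^mu,\nabla^mv)+(1-\theta)(\nabla^{m-1}p,\nabla^{m-1}\operatorname{div}v).$$
Then
$$\nabla p=W-\nabla h-(\Delta u-\nabla\operatorname{div}u).\tag{2.1}$$

Let $\varphi$ be smooth. A tuple $(u,p,F,g)$, with $u,p,g\in C_c^\infty(\overline\Omega)$ and $F\in L^2(\Omega)$, is *admissible* if the following holds.

* For $m=1$: $F=W$, $g$ is vector valued, and on $\partial\Omega$ we have $u=0$, $g=0$ and $|h|\le|\nabla g|$.
* For $m=2$: $\Delta W=\operatorname{div}F$ in $\Omega$, $g=h$, and on $\partial\Omega$ we have $u=0$, $\nabla u=0$ and $p=0$.

In both cases $g=0$ on $\partial\Omega$, and $a_m(u,p;v)=-(F,\nabla^{m-1}v)$ for $v\in H_0^m(\Omega)^n$. The function $g$ encodes the compatibility condition that $h$ must satisfy at corners. Constants may depend on its number of components. Set
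$$N^2=\|\nabla^{m+1}u\|^2+\|\nabla^mp\|^2,\qquad D^2=\|F\|^2+\|\nabla^mh\|^2+\|\nabla^2g\|^2.$$

**Theorem 3.** Let $n\ge1$. For every smooth $\Omega\in\mathcal G_L$ and every admissible tuple, $N\lesssim D$.

For $n=1$, $\Omega$ is a half-line and $F=W^{(m-1)}$. The identities $p'=W-h'$ and $u'=\theta p+h$ prove the theorem, without using $g$. From now on $n\ge2$.

When $0\in\partial\Omega$, let $\mathcal X(\Omega)$ be the space of pairs in $H^m(B_1)^n\times H^{m-1}(B_1)$ that vanish outside $\Omega$. Such a pair is a *null solution* if $\operatorname{div}u=\theta p$ and $a_m(u,p;v)=0$ for all $v\in H^m_0(\Omega_1)^n$.

## 3. Homogeneous solutions in convex cones

**Proposition 4.** Let $K\in\mathcal G_L$ be a cone with vertex $0$ that is not a half-space. Let $(u,p)$ be a complex null solution, homogeneous of degrees $z$ and $z-1$, where
$$z=m-\tfrac n2+\zeta,\qquad \zeta=s+it,\qquad 0<s\le1.$$
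Then $(u,p)=0$, unless $(n,m,\theta,\zeta)=(2,1,0,1)$.

### 3.1. Proof for $n\ge3$

Let $\mathbb H\supset K$ be an open half-space with $0$ on its boundary, and let $\mathbb S_+=\mathbb H\cap\mathbb S^{n-1}$. In this subsection, norms and Hermitian pairings are taken on the sphere. By (Z) and radial averaging, $u\in H_0^m(K\cap\mathbb S^{n-1})$ and $p\in H_0^{m-1}(K\cap\mathbb S^{n-1})$.

Put $A=-\Delta_{\mathbb S}+(n/2-1)^2$. For $j=0,1,2$, the operator $(-\Delta)^j$ acts on functions of degree $j-n/2+\zeta$ as
$$1,\qquad A-\zeta^2,\qquad (A-(\zeta+1)^2)(A-(\zeta-1)^2),$$
respectively. Let $Q^j_\zeta$ be the corresponding form on $H_0^j(\mathbb S_+)$. Suppose $\|w\|=1$ and put $X=\langle Aw,w\rangle$. The first Dirichlet eigenvalue of the hemisphere is $n-1$, so $X\ge n^2/4\ge9/4$. Moreover,
$$Q^1_\zeta[w]=X-\zeta^2,\qquad Q^2_\zeta[w]=\|(A-1)w\|^2-2(X+1)\zeta^2+\zeta^4.\tag{3.1}$$

Put
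$$k=\frac{1-\theta}\theta\in[0,\infty],\qquad c=m-1+\frac n2+\frac{2m}k,\qquad\kappa=\frac{2s}{c-\zeta},$$
with $\kappa=0$ if $k=0$. For $u,v\in H_0^m(\mathbb S_+)^n$, both extended with degree $z$, define
$$\mathcal F_\zeta(u,v)=Q^m_\zeta(u,v)+kQ^{m-1}_\zeta(\operatorname{div}u,\operatorname{div}v)+\kappa\,Q^m_{\zeta+1}(x\cdot u,x\cdot v).$$
If $k=\infty$, we allow only divergence-free fields and omit the middle term.

Let $\operatorname{div}u=\theta p$, $q=(1-\theta)(-\Delta)^{m-1}p$ and $\mathcal L=(-\Delta)^mu-\nabla q$. The field $q\bar v$ has degree $1-n+2s$. Therefore
$$\langle\nabla q,v\rangle=2s\langle q,x\cdot v\rangle-\langle q,\operatorname{div}v\rangle.$$
For $k>0$, Euler's relation and the identity $\Delta^m(x\cdot u)=x\cdot\Delta^mu+2m\Delta^{m-1}\operatorname{div}u$ give
$$x\cdot\mathcal L=(-\Delta)^m(x\cdot u)+(c-\zeta)q.$$
Combining these, we obtain
$$\mathcal F_\zeta(u,v)=\langle\mathcal L,v\rangle+\kappa\langle x\cdot\mathcal L,x\cdot v\rangle,\tag{3.2}$$
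which also holds for $k=0$. In particular, our solution satisfies $\mathcal F_\zeta[u]=0$.

**Real $\zeta$, $k<\infty$.** For $s\in[0,1]$, the forms $\mathcal F_s$ are Hermitian, depend continuously on $s$, and satisfy a uniform Gårding inequality on $H_0^m(\mathbb S_+)^n$. By (3.1), $\mathcal F_0$ is positive definite.

Suppose the lowest eigenvalue vanishes at some $s\in(0,1]$, with eigenvector $w$. The map $v\mapsto v+\kappa(x\cdot v)x$ is onto, because $\kappa\ge0$. So by (3.2), the extension of $w$ is a null solution in the half-space $\mathbb H$; its energy is locally finite because $s>0$. By (S), $\nabla^mw$ is bounded near $0$. It has degree $s-n/2<0$, so $w=0$, a contradiction.

Thus $\mathcal F_s$ is positive definite for $0\le s\le1$, and $u=0$. The case $k=0$ also gives
$$Q^2_s\ge0\qquad(0\le s\le1).\tag{3.3}$$

**Real $\zeta$, $k=\infty$.** Letting $k\to\infty$ shows that $\mathcal F_s\ge0$ on divergence-free fields. Since $\mathcal F_s[u]=0$, we get $\mathcal F_s(u,v)=0$ for all divergence-free $v\in H_0^m(\mathbb S_+)^n$. This says that $\langle(-\Delta)^mu,Y\rangle=0$, where
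$$Y=|x|^{-2s}\big(v+\kappa|x|^{-2}(x\cdot v)x\big).$$
Since $n+z-1-2s=c-s$, we have $\operatorname{div}Y=|x|^{-2s}\operatorname{div}v$. We may therefore take $Y=e_i\partial_j\psi-e_j\partial_i\psi$, for any smooth $\psi$ of degree $z-2s+1$ with compact angular support in $\mathbb S_+$.

Hence $\Delta^mu$ is curl free in $\mathbb H$. It is also divergence free, so $\Delta^{m+1}u=0$ and $u$ is analytic in $\mathbb H$. It vanishes on the nonempty open set $\mathbb H\setminus\overline K$. Thus $u=0$.

**Nonreal $\zeta$.** Write $\mathcal J(Z)=-\operatorname{Im}Z/t$. For $\|w\|=1$, (3.1) and (3.3) give
$$\mathcal J(Q^1_\zeta[w])=2s,\qquad \operatorname{Re}Q_\zeta^1[w]=X-s^2+t^2>0,$$
$$\mathcal J(Q^2_\zeta[w])=4s(X+1-s^2+t^2),$$
$$\operatorname{Re}Q^2_\zeta[w]=Q^2_s[w]+t^2(2X+2-6s^2+t^2)\ge0.$$
This settles $k=0$.

For $k>0$, apply $\mathcal J$ to the identity $(c-\zeta)\mathcal F_\zeta[u]=0$, using
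$$\mathcal J((c-\zeta)Z)=\operatorname{Re}Z+(c-s)\mathcal J(Z).$$
If $m=1$, all three terms are nonnegative, and the first is positive unless $u=0$.

If $m=2$, then $c-s\ge3/2$. The first term is at least $\frac32\cdot4s\cdot\frac94\|u\|^2=\frac{27}2s\|u\|^2$. The second is nonnegative. The third is at least
$$8s(s+1)\big(\tfrac{13}4-(s+1)^2\big)\|x\cdot u\|^2\ge-12s\|u\|^2.$$
Again $u=0$.

**The pressure.** If $\theta>0$, then $u=0$ gives $p=0$. If $\theta=0$, then $\Delta^{m-1}p$ is constant in $K$ and has a degree with negative real part, so it vanishes. Then $Q^{m-1}_\zeta[p]=0$, and $p=0$. ∎

### 3.2. Proof for $n=2$

In polar coordinates $(r,\eta)$, write $K=\{|\eta|<\alpha/2\}$ with $0<\alpha<\pi$. Put
$$u_\pm=u_1\pm iu_2,\qquad\Phi_\pm=p\pm i\operatorname{curl}u,\qquad\gamma=\frac{1-\theta}{1+\theta}\in[0,1].$$
With $\partial=(\partial_1-i\partial_2)/2$, the system is equivalent to
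$$\Delta^{m-1}\bar\partial\Phi_+=0,\qquad 4\partial u_+=(1+\theta)(\Phi_+-\gamma\Phi_-),\tag{3.4}$$
together with the equations obtained by exchanging $+$ with $-$ and $\partial$ with $\bar\partial$. For homogeneous functions these are ordinary differential equations in $\eta$. The boundary conditions are $u_\pm=0$ and, if $m=2$, also $\Phi_\pm=0$.

**The characteristic equation.** We have $\Phi_\pm=A_\pm r^{z-1}\Gamma(\pm\eta)$ for constants $A_\pm$. For $m=1$, $\Gamma=e^{i(\zeta-1)\eta}$. For $m=2$,
$$\Gamma=\frac{\sin(\zeta\alpha)\,e^{i(\zeta-2)\eta}-\sin((\zeta-1)\alpha)\,e^{i\zeta\eta}-\sin\alpha\; e^{-i\zeta\eta}}{\zeta-1},$$
understood as its nonzero limit when $\zeta=1$. Indeed, the equation for $\Phi_+$ then has order three, and the two boundary conditions are independent because $\sin\zeta\alpha\neq0$.

Next,
$$2\partial(r^zU)=-ir^{z-1}e^{-i(z+1)\eta}(e^{iz\eta}U)'.$$
So the equations for $u_\pm$ can be solved with zero boundary values exactly when $A_\pm I_+=\gamma A_\mp I_-$, where $I_\pm=\int_{-\alpha/2}^{\alpha/2}\Gamma e^{\pm i(z+1)\eta}\,d\eta$. For $m=1$, $I_+=\sin(\zeta\alpha)/\zeta$ and $I_-=\sin\alpha$. For $m=2$,
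$$I_+=\frac{\sin^2\zeta\alpha-\zeta^2\sin^2\alpha}{\zeta(\zeta^2-1)},\qquad I_-=\frac{\sin\alpha\,(\zeta\sin\alpha\cos\zeta\alpha-\cos\alpha\sin\zeta\alpha)}{\zeta^2-1}.$$
A nonzero solution exists if and only if $I_+^2=\gamma^2I_-^2$.

Let $\Xi=\sin(\zeta\alpha)/(\zeta\sin\alpha)$. We have $|\sin\zeta\alpha|^2=\sin^2s\alpha+\sinh^2t\alpha$, and the sine is strictly concave on $[0,\pi]$. Hence $|\Xi|>1$ on the strip $|s|\le1$, except at $\zeta=\pm1$. This proves the case $m=1$.

For $m=2$ it shows that $I_+\ne0$, since $\Xi'(1)=\alpha\cot\alpha-1\neq0$. The ratio
$$R(\zeta)=\frac{I_-}{I_+}=\frac{\cos\zeta\alpha-\Xi\cos\alpha}{\Xi^2-1}$$
is even, is holomorphic near the closed strip, and tends to $0$ as $|t|\to\infty$. It suffices to show that $R$ takes no real value of modulus at least $1$ on the strip.

Suppose it does, and take such a value of largest modulus. By the open mapping theorem and evenness, it is attained at some $\zeta=1+it$. Now
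$$R(1)=\frac{\alpha-\sin\alpha\cos\alpha}{2(\sin\alpha-\alpha\cos\alpha)}\in(0,1),$$
because the denominator minus the numerator vanishes at $\alpha=0$ and has derivative $2\sin\alpha\,(\alpha-\sin\alpha)>0$. So $t\neq0$. Choosing $\theta$ so that $\gamma=1/|R(1+it)|$, we obtain a nonzero solution of degree $z=2+it$.

**Excluding this solution.** Let $\tau_1,\tau_2$ be the unit vectors along the two sides of $K$, and put $(u^j,p^j)=\partial_{\tau_j}(u,p)$. The matrix
$$b_{jl}=\int_{K\cap\{0<\log r<1\}}\Delta u^j\cdot\Delta\bar u^l+\theta(1-\theta)\nabla p^j\cdot\nabla\bar p^l$$
is Hermitian. Substitute $\theta p^l=\operatorname{div}u^l$ and integrate by parts twice. The volume term vanishes by the equation. The contributions of the two arcs cancel by homogeneity. Since $u^l=0$ on the sides,
$$b_{jl}=\int_{\text{sides}}\Delta u^j\cdot\partial_\nu\bar u^l+(1-\theta)\,\partial_\nu p^j\operatorname{div}\bar u^l.\tag{3.5}$$

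On side $l$ we have $\nabla u^l=0$. On side $j\neq l$ we have $\tau_l\cdot\nu=-\sin\alpha$, $\nabla^2u=\Delta u\otimes\nu\otimes\nu$ and $\nabla p=(\partial_\nu p)\nu$. Both $\Delta u$ and $\nabla p$ have degree $it$. Hence
$$b_{12}=-itN_1\sin\alpha,\qquad b_{21}=-itN_2\sin\alpha,$$
where $N_j$ is the constant value of $|\Delta u|^2+\theta(1-\theta)|\partial_\nu p|^2$ on side $j$.

Since $b_{12}=\overline{b_{21}}$, we get $N_1+N_2=0$. So $\nabla^2u=0$ on both sides, and (3.5) gives $b_{11}=b_{22}=0$. Thus $\Delta u$ is constant, hence zero. As $u$ has zero Cauchy data, $u=0$. Then $\Phi_+=\Phi_-$. But $\Gamma(\eta)$ and $\Gamma(-\eta)$ are linearly independent, so $A_\pm=0$. This is a contradiction. ∎

### 3.3. The exceptional case

**Lemma 5.** Let $n=2$ and let $K$ be as above. For a constant $b$, consider $\Delta u+\nabla p=0$ and $\operatorname{div}u=b$ in $K$, with $u=0$ on $\partial K$ and $u$ homogeneous of degree one. The solutions are exactly
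$$u=bu_*,\qquad p=bc_*\log r+\text{const},$$
for a fixed field $u_*$ and $c_*=2/(1-\alpha\cot\alpha)>0$.

*Proof.* Write $u=r(Ue_r+Ve_\eta)$. Then $2U+V'=b$ and $\operatorname{curl}u=2V+V''/2$. The momentum equation is the Cauchy–Riemann system for $(p,\operatorname{curl}u)$. Hence $\operatorname{curl}u=c_0+c_1\eta$ and $p=c_1\log r+\text{const}$. It follows that
$$V=(c_0+c_1\eta)/2+c_2\sin2\eta+c_3\cos2\eta.$$
The conditions $V=0$ and $V'=b$ at $\pm\alpha/2$ are equivalent to $c_0=c_3=0$, $c_1=bc_*$ and $c_2=-c_1\alpha/(4\sin\alpha)$. ∎

## 4. Decay and summation over scales

**Lemma 6 (compactness).** Let $\Omega^j\in\mathcal G_L$ have graph functions $\varphi_j\to\varphi$ locally uniformly, with $\varphi_j(0)=0$. Let $\theta_j\to\theta$, and let $(u_j,p_j)\in\mathcal X(\Omega^j)$ be bounded. Assume that

* $h_j=\operatorname{div}u_j-\theta_jp_j$ converges in $H^{m-1}(B_1)$;
* the norm of $a_m(u_j,p_j;\cdot)$ on $H_0^m(\Omega^j_1)^n$ tends to zero.

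Then a subsequence converges in $H^m(B_r)^n\times H^{m-1}(B_r)$ for every $r<1$. The limit lies in $\mathcal X(\Omega)$ and satisfies $a_m(u,p;\cdot)=0$ on $H_0^m(\Omega_1)^n$.

*Proof.* Take a weakly convergent subsequence. Every compact subset of $\Omega_1$ lies in $\Omega_1^j$ for large $j$, so the limit satisfies the equation.

Let $0\le\chi\in C_c^\infty(B_r)$. By (Z), we may test with $\chi u_j$, and the limit equation with $\chi u$. By Rellich's theorem and the convergence of $h_j$, all terms containing $h_j$ or a derivative of $\chi$ converge. Hence
$$\int\chi\big(|\nabla^mu_j|^2+\theta_j(1-\theta_j)|\nabla^{m-1}p_j|^2\big)$$
converges to the same expression for $(u,p)$. Both parts are weakly lower semicontinuous, so $u_j\to u$ in $H^m_{\rm loc}(B_1)$.

Put $\pi_j=(1-\theta_j)p_j$ and $\pi=(1-\theta)p$. Fix $\psi\in C_c^\infty(\Omega_r)$ with integral one. By (B), there is a bounded sequence $v_j\in H_0^m(\Omega^j_r)^n$ with $\operatorname{div}v_j=\chi\pi_j-\psi\int\chi\pi_j$. We may assume $v_j\rightharpoonup v\in H_0^m(\Omega_r)^n$. Then
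$$(\nabla^{m-1}\pi_j,\nabla^{m-1}\operatorname{div}v_j)=-(\nabla^mu_j,\nabla^mv_j)+o(1)\to-(\nabla^mu,\nabla^mv)=(\nabla^{m-1}\pi,\nabla^{m-1}\operatorname{div}v).$$
Thus $\int\chi|\nabla^{m-1}\pi_j|^2\to\int\chi|\nabla^{m-1}\pi|^2$, so $\pi_j\to\pi$ in $H^{m-1}_{\rm loc}(B_1)$. Finally, $p_j=\pi_j+\operatorname{div}u_j-h_j$. ∎

**Lemma 7.** Let $K$ be as in Proposition 4, and let $(u,p)$ be a null solution. Then
$$r^{-1}\big(\|\nabla^mu\|_{K_r}+\|\nabla^{m-1}p\|_{K_r}\big)\to0\qquad(r\to0).$$
If $(n,m,\theta)=(2,1,0)$, this holds after subtracting a suitable constant from $p$.

*Proof.* Consider the Banach space of complex null solutions, taken modulo constant pressures in the exceptional case. The dilations
$$T_r(u,p)=\big(r^{n/2-m-1}u(r\,\cdot),\ r^{n/2-m}p(r\,\cdot)\big),\qquad0<r\le1,$$
form a strongly continuous multiplicative semigroup. By Lemma 6, $T_{1/2}$ is compact.

Suppose its spectral radius is at least $1$. Then it has a finite-dimensional eigenspace with an eigenvalue of modulus at least $1$. This eigenspace is invariant under all $T_r$. So it contains $U\ne0$ with $T_rU=r^{\zeta-1}U$ for all $r$, where $\operatorname{Re}\zeta\le1$. Thus $U$ is homogeneous with $z=m-n/2+\zeta$, and finiteness of its norm forces $\operatorname{Re}\zeta>0$. This contradicts Proposition 4.

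In the exceptional case we obtain homogeneity only of $u$ and $\nabla p$. If $\zeta\neq1$, adding a constant makes $p$ homogeneous, and Proposition 4 applies. If $\zeta=1$, Lemma 5 applies with $b=0$.

Hence $\|T_r\|\le Cr^\beta$ for some $\beta>0$. In the exceptional case, this also shows that the means of $p$ over $K_r$ converge, and we subtract their limit. ∎

Let $0\in\partial\Omega$. If $(n,m)=(2,1)$, let $P(r)$ be the mean of $p$ over $\Omega_r$. In all other cases put $P(r)=0$. For an admissible tuple define
$$E(r)^2=r^{-2}\big(\|\nabla^mu\|_{\Omega_r}^2+\|\nabla^{m-1}(p-P(r))\|^2_{\Omega_r}\big),\qquad\Pi(r)=\theta P(r)^2,$$
$$G(r)^2=r^{-2}\big(\||x|F\|^2_{\Omega_r}+\|\nabla^{m-1}h\|^2_{\Omega_r}+\|\nabla g\|^2_{\Omega_r}\big).$$
These quantities are compatible with the dilations $T_r$. For $r'\le r$,
$$E(r')+|P(r')-P(r)|\le C_{r/r'}E(r),\qquad\theta|P(r)|\lesssim E(r)+G(r).\tag{4.1}$$

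**Proposition 8.** Suppose that $\nabla\varphi$ takes two values at distance at least $\varepsilon>0$ on $\{|x'|<\rho\}$. Let $\mathcal R=\{2^j\rho:j\ge0\}$. Then
$$\sum_{r\in\mathcal R}\big(E(r)^2+G(r)^2\big)+\sup_{r\in\mathcal R}\Pi(r)\le C_\varepsilon D^2.$$

*Proof.* Constants in this proof may depend on $\varepsilon$.

**Step 1: the data.** The terms of $\sum G(r)^2$ containing $F$ sum to at most $C\|F\|^2$. For $n\ge3$, the other terms are controlled by Hardy's inequality $\|w/|x|\|\lesssim\|\nabla w\|$. This holds on $C_c^\infty(\overline\Omega)$ by flattening and reflection.

Let $n=2$ and $r\ge C\rho$, and let $M$ be the mean of $\nabla g$ over $\Omega_r$. The Sobolev and trace inequalities in $W^{1,1}$ give
$$\|\nabla g-M\|_{\Omega_r}+\|\nabla g-M\|_{L^1(\partial\Omega\cap B_r)}\lesssim\|\nabla^2g\|_{L^1(\Omega_r)}.$$
Since $\varphi'$ is monotone, $\partial\Omega\cap B_r$ contains two arcs of length comparable to $r$ whose slopes differ by at least $\varepsilon$. On both arcs, $\nabla g$ annihilates the tangent vector. It follows that $r|M|\lesssim\|\nabla^2g\|_{L^1(\Omega_r)}$. Hence $\|\nabla g\|_{\Omega_r}$ and $\|\nabla g\|_{L^1(\partial\Omega\cap B_r)}$ obey the same bound.

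For $m=2$ we have $h=g$. For $m=1$, the boundary inequality $|h|\le|\nabla g|$ gives
$$\|h\|_{\Omega_r}\lesssim\|\nabla h\|_{L^1(\Omega_r)}+\|\nabla^2g\|_{L^1(\Omega_r)}.$$
Finally, for any $w$, Cauchy–Schwarz gives
$$\sum_r r^{-2}\|w\|^2_{L^1(\Omega_r)}\lesssim\sum_rr^{-1}\int_{\Omega_r}|x||w|^2\lesssim\|w\|^2.$$
The radii $r<C\rho$ are handled by $G(r)\le2G(2r)$. Thus $\sum_{\mathcal R}G^2\lesssim D^2$ in all cases.

**Step 2: decay at almost conical scales.** By convexity, $V(r)=r^{-n}|\Omega_r|$ is nonincreasing. We claim that there is an integer $J=J(n,L,\varepsilon)$ with the following property. If $r\ge2^J\rho$ and $V(2^{-J}r)-V(r)\le1/J$, then for some $r'=2^{-l}r$ with $1\le l\le J$,
$$E(r')^2+\Pi(r')\le\tfrac12E(r)^2+\Pi(r)+JG(r)^2.\tag{4.2}$$

Otherwise, take a counterexample for each $J=j$ and rescale it to $r=1$. With $b_j=\theta_jP_j(1)$,
$$\Pi_j(r')-\Pi_j(1)=2b_j\big(P_j(r')-P_j(1)\big)+\theta_j\big(P_j(r')-P_j(1)\big)^2.$$
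By (4.1), failure of (4.2) at $r'=1/2$ gives
$$jG_j(1)^2<CE_j(1)\big(E_j(1)+G_j(1)\big).$$
We may therefore normalize $E_j(1)=1$, and then $G_j(1)\to0$. Along a subsequence, $b_j\to b$, $\theta_j\to\theta$, and the domains converge.

For the limit domain, $V$ is constant on $(0,1]$. So in $B_1$ it coincides with its tangent cone $K$ at $0$. Since $\rho_j\to0$, the hypothesis on $\nabla\varphi_j$ gives two distinct supporting hyperplanes at $0$. Thus $K$ is not a half-space.

By (H), the norm of $a_m(u_j,p_j;\cdot)$ on $H^m_0(\Omega_1^j)^n$ is at most $CG_j(1)$. Apply Lemma 6 to $(u_j,p_j-P_j(1))$, extended by zero. The limit solves the homogeneous momentum equation with $\operatorname{div}u=\theta p+b$ in $K_1$. It also satisfies
$$E(r)^2+2bP(r)+\theta P(r)^2\ge\tfrac12\qquad(r=2^{-l},\ l\ge1).\tag{4.3}$$
Now let $r\to0$.

* If $(n,m)\ne(2,1)$, then $b=P=0$, and $E(r)\to0$ by Lemma 7.
* If $(n,m)=(2,1)$ and $\theta>0$, then $(u,p+b/\theta)$ is a null solution. By Lemma 7, the left side of (4.3) tends to $-b^2/\theta$.
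* If $(n,m,\theta)=(2,1,0)$, then $(u-bu_*,\,p-bc_*\log|x|)$ is a null solution. The left side of (4.3) tends to $0$ if $b=0$. Otherwise it equals $2c_*b^2\log r+O(1)$, which tends to $-\infty$ because $c_*>0$.

Each case contradicts (4.3), and the claim follows.

**Step 3: iteration.** Start from a large $r_0\in\mathcal R$. As long as $r_k\ge2^J\rho$, choose $r_{k+1}$ by (4.2) if the condition on $V$ holds. Otherwise put $r_{k+1}=2^{-J}r_k$.

Since $0\le V\le|B_1|$, there are at most $J|B_1|$ steps of the second kind. By (4.1), each multiplies $E^2+\Pi$ by at most a constant. Summing (4.2) over an uninterrupted run of steps of the first kind, from $r_i$ to $r_l$, gives
$$\tfrac12\sum_{i<k\le l}E(r_k)^2+\Pi(r_l)\le\tfrac12E(r_i)^2+\Pi(r_i)+CD^2.$$
There are boundedly many runs, so
$$\sum_kE(r_k)^2+\sup_k\Pi(r_k)\lesssim E(r_0)^2+\Pi(r_0)+D^2.$$
The skipped radii and the last few radii are controlled by (4.1). By compact support, $E(r_0)$ and $\Pi(r_0)$ tend to $0$ as $r_0\to\infty$. ∎

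## 5. Regions with an almost tangent direction

For $(n,m)=(2,1)$ we need a slightly larger class of tuples. A *shifted* tuple has an additional function $b\in C_c^\infty(\overline\Omega)$, and the boundary condition $|h|\le|\nabla g|$ is replaced by $|h-\theta b|\le|\nabla g|$. For such a tuple we add $\theta^2\|\nabla b\|^2$ to $D^2$. In all other cases $b=0$.

**Proposition 9.** Assume Theorem 3 in dimension $n-1$. There is $\varepsilon_0\in(0,1)$, with the same dependence as the other constants, such that the following holds. Let $Z$ be the support of $(u,p,g,b)$.

1. If $Z\cap\partial\Omega=\emptyset$, then $N\lesssim D$.
2. If $|\partial_e\delta|\le\varepsilon\le\varepsilon_0$ on $Z$ for some unit vector $e$, then
$$N^2\lesssim D^2+\mathcal B,\qquad\mathcal B:=\varepsilon\theta\int_{\partial\Omega}|p+b||\nabla b|.$$

*Proof.* In case 1, $\|\nabla^{m-1}W\|\le\|F\|$. The field $\Delta u-\nabla\operatorname{div}u$ is divergence free, hence orthogonal to gradients. So (2.1) bounds $\nabla^mp$, and the definition of $W$ then bounds $\nabla^{m+1}u$.

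In case 2, write $\nu_e=\nu\cdot e$ and
$$S_u=\|\nabla^m\partial_eu\|,\qquad S_p=\|\nabla^{m-1}\partial_ep\|.$$
A subscript $\tau$ denotes the tangential part on $\partial\Omega$. Let $\mathrm{II}=\nabla_\tau\nu\ge0$ be the second fundamental form. On $Z\cap\partial\Omega$, the normal lies in
$$\Sigma=\{\nu\in\mathbb S^{n-1}:|\nu_e|\le\varepsilon,\ \nu_n\le-c_L\},\qquad c_L=(1+L^2)^{-1/2}.$$

**Step 1: three boundary tools.** For compactly supported Lipschitz $v$ and smooth $w$,
$$\int_\Omega(\partial_iv\,\partial_jw-\partial_jv\,\partial_iw)=\int_{\partial\Omega}v\,(\nu_i\partial_j-\nu_j\partial_i)w.\tag{5.1}$$
In particular, the right side is at most $2\|\nabla v\|\|\nabla w\|$ in modulus.

The formulas $\nabla_\tau\nu_e=\mathrm{II}\,e_\tau$ and $\operatorname{div}_\tau e_\tau=-\nu_e\operatorname{tr}\mathrm{II}$, and their analogues for $e_n$, give
$$\operatorname{div}_\tau(\nu_ee_\tau)=\mathrm{II}(e_\tau,e_\tau)-\nu_e^2\operatorname{tr}\mathrm{II},\qquad-\operatorname{div}_\tau\frac{(e_n)_\tau}{\nu_n}\ge\operatorname{tr}\mathrm{II}.\tag{5.2}$$
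Let $w\in C_c^\infty(\overline\Omega)$ vanish on $\partial\Omega$, and put $\beta=\partial_\nu w$. Then (5.1) and (5.2) give the directional Kadlec inequality
$$(\Delta w,\partial_e^2w)-\|\nabla\partial_ew\|^2=\int_{\partial\Omega}\beta\,e_\tau\cdot\nabla_\tau(\beta\nu_e)=\frac12\int_{\partial\Omega}\beta^2\big(\mathrm{II}(e_\tau,e_\tau)+\nu_e^2\operatorname{tr}\mathrm{II}\big)\ge0.\tag{5.3}$$

The third tool is a nonlinear extension.

> **(E)** Let $M$ be a Lipschitz matrix field supported in $Z$, with $M=\gamma\otimes\nu$ on $\partial\Omega$ for some vector field $\gamma$. Let $\psi:\Sigma\to\mathbb R$ satisfy $\sup|\psi|+\operatorname{Lip}\psi\lesssim\varepsilon$. Then each $\psi(\nu)\gamma_k$ is the trace of a Lipschitz function $Y$, supported in $Z$, with $\|\nabla Y\|\lesssim\varepsilon\|\nabla M\|$.

To prove (E), write $\gamma\otimes\nu=\beta\otimes(\xi,-1)$ with $|\xi|\le L$. For two such matrices, comparing first the last column and then the others gives
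$$|\beta-\beta'|+|\beta||\xi-\xi'|\lesssim|\gamma\otimes\nu-\gamma'\otimes\nu'|.$$
Hence $\gamma\otimes\nu\mapsto\psi(\nu)\gamma_k$ is $C\varepsilon$-Lipschitz on $\{\gamma\otimes\nu:\gamma\in\mathbb R^n,\ \nu\in\Sigma\}$. Extend it to all matrices with the same Lipschitz constant, and compose it with $M$.

**Step 2: the bound for $S_u$.** We show that
$$S_u^2\lesssim\varepsilon N^2+DN+\mathcal B.\tag{5.4}$$

First let $m=1$. Let $h^\sharp$ be the truncation of $h-\theta b$ to the interval $[-|\nabla g|,|\nabla g|]$. Put
$$H=h^\sharp\,\frac{(\nabla g)^T\nabla g}{|\nabla g|^2},\qquad M=\nabla u-H,$$
with $H=0$ where $\nabla g=0$. The matrix $H$ is a Lipschitz function of $(h-\theta b,\nabla g)$, so $\|\nabla H\|\lesssim D$. On $\partial\Omega$ it equals $(h-\theta b)\nu\otimes\nu$. Hence on $\partial\Omega$,
$$M=\gamma\otimes\nu,\qquad\gamma\cdot\nu=\theta(p+b).$$

Apply (5.1), and then replace $\partial_eu$ by $Me$ in the boundary integral. By (5.1) again, the replacement costs $O(DN)$. Thus
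$$
\begin{aligned}
(\nabla p,\partial_e^2u)-(\partial_ep,\partial_e\operatorname{div}u)&=\sum_i\int_{\partial\Omega}\partial_eu_i\,(\nu_e\partial_i-\nu_i\partial_e)p\\
&=\int_{\partial\Omega}\big(\nu_e^2\gamma-(\gamma\cdot\nu)\nu_ee\big)\cdot\nabla_\tau p+O(DN).
\end{aligned}
$$
Let $X=(\nu_ee-\varepsilon^2e_n/\nu_n)_\tau$. By (5.2), $|X|\lesssim\varepsilon$ and $\operatorname{div}_\tau X\ge0$ on $Z\cap\partial\Omega$. The last integral equals
$$\int_{\partial\Omega}\Big(\nu_e^2\gamma-\varepsilon^2\frac{\gamma\cdot\nu}{\nu_n}e_n\Big)\cdot\nabla_\tau p\;-\;\theta\int_{\partial\Omega}(p+b)X\cdot\nabla_\tau p.$$
Since $(\nabla_\tau p)_j=\sum_i\nu_i(\nu_i\partial_j-\nu_j\partial_i)p$, (E) and (5.1) bound the first term by $C\varepsilon(N+D)N$. The second term, including its sign, equals
$$\frac\theta2\int_{\partial\Omega}(p+b)^2\operatorname{div}_\tau X+\theta\int_{\partial\Omega}(p+b)X\cdot\nabla b\ \ge\ -C\mathcal B.$$
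Also,
$$(\partial_ep,\partial_e\operatorname{div}u)=\theta\|\partial_ep\|^2+(\partial_ep,\partial_eh)\ge-DN.$$
Together with (5.3) for the components of $u$, these estimates yield
$$\|\nabla\partial_eu\|^2\le(W,\partial_e^2u)+C(\varepsilon N^2+DN+\mathcal B).\tag{5.5}$$
This proves (5.4) for $m=1$.

For $m=2$, each tuple $(\partial_ju,\partial_jp,\partial_jW,h)$ is admissible for the second-order problem. Summing (5.5) over $j$ gives
$$S_u^2\le(\nabla W,\nabla\partial_e^2u)+C(\varepsilon N^2+DN).$$
On $\partial\Omega$ we have $\nabla^2u=\beta\otimes\nu\otimes\nu$ for some vector field $\beta$. Apply (E) with $M=\nabla\partial_nu$ and $\psi=\nu_e^2/\nu_n$. This gives a field $Y$ with $Y=\partial_e^2u$ on $\partial\Omega$ and $\|\nabla Y\|\lesssim\varepsilon N$. Testing $\Delta W=\operatorname{div}F$ with $\partial_e^2u-Y\in H_0^1$, we get
$$(\nabla W,\nabla\partial_e^2u)=(\nabla W,\nabla Y)+(F,\nabla(\partial_e^2u-Y))\lesssim\varepsilon N^2+DN.$$
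This proves (5.4).

**Step 3: the bound for $S_p$.** We show that for every $\Lambda\ge1$,
$$S_p\lesssim\Lambda^{1/2}(D+S_u)+(\Lambda^{-1/2}+\Lambda^{1/2}\varepsilon)N.\tag{5.6}$$

Let $q=\partial_e\Delta^{m-1}p$. By (2.1), $\nabla q$ is a sum of $m$-th derivatives of $L^2$ functions with norms at most $C(D+S_u)$. We may assume $0\in\partial\Omega$. Fix a bump function $\psi_0$ of integral one supported in $B_1\cap\{x_n>L|x'|\}$. Given $\psi\in C_c^\infty(\Omega)$, apply (B) on $\Omega_R$ to $\psi-(\int\psi)R^{-n}\psi_0(\cdot/R)$. For large $R$, the correction vanishes on the support of $q$, and its $H^1$ norm tends to zero. Hence
$$|(q,\psi)|\lesssim(D+S_u)\|\nabla^{m-1}\psi\|.\tag{5.7}$$
For $m=1$ this proves (5.6).

For $m=2$, put $v=\partial_ep$ and $v^\Lambda(x)=v\big(x+(\Lambda-1)\delta(x)e_n\big)$. The change of variables has Jacobian $\Lambda$ and fixes $\partial\Omega$. So $v-v^\Lambda\in H_0^1(\Omega)$, and
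$$\|\nabla v^\Lambda\|\lesssim\Lambda^{1/2}S_p,\qquad\|\partial_ev^\Lambda\|_{Z}\le\Lambda^{-1/2}(1+\Lambda\varepsilon)S_p.$$
By (5.3) applied to $p$,
$$S_p^2\le(\Delta p,\partial_ev)=-(q,v-v^\Lambda)+(\Delta p,\partial_ev^\Lambda).$$
Now (5.7) gives (5.6).

**Step 4: slicing.** We show that
$$N\lesssim D+S_u+S_p+\varepsilon N.\tag{5.8}$$

Assume $\varepsilon_0\le c_L/2$ and $Z\neq\emptyset$. Then $\Sigma\ne\emptyset$, so $a=e_n-(e_n\cdot e)e$ has length at least $c_L/2$. Put $\ell=(e_n\cdot e)a/|a|^2$, and use the volume-preserving coordinates
$$x=y+(\ell\cdot y+t)e,\qquad y\in e^\perp,\quad t\in\mathbb R.$$
In an orthonormal basis of $e^\perp$, we have $\partial_{y_i}=\partial_i+\ell_i\partial_e$. Moreover, $a\cdot\nabla_y$ is the original vertical derivative. Hence each slice $\Omega^t=\{y:x\in\Omega\}$ is a smooth convex epigraph in the direction $a$, with Lipschitz constant depending only on $L$.

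Write $u=u'+u_ee$ with $u'\perp e$. On each slice, apply Theorem 3 to $(u',p)$. Apply it also to the scalar function $u_e$: take $\theta=1$, the field $(u_e,0,\dots,0)$, and its divergence as the pressure, so that its $h$ is zero. The data of these two problems are
$$h'=\operatorname{div}_yu'-\theta p=h+(\ell-e)\cdot\partial_eu,\qquad W'=\big(\Delta_yu'+(1-\theta)\nabla_yp,\ \Delta_yu_e\big).$$
The difference $W'-W$ is a bounded constant-coefficient combination of $\nabla\partial_eu$ and $\partial_ep$. Therefore
$$\|\nabla^mh'\|+\|\nabla^{m-1}(W'-W)\|\lesssim D+S_u+S_p.$$

For $m=1$ and $n\ge3$, on the boundary of the slice,
$$|h'|\le|\nabla g|+C\varepsilon|\nabla u|\lesssim|\nabla_yg|+\varepsilon|\nabla_yu|.$$
So $g'=C(g,\varepsilon u)$ makes the slice tuple admissible. For $n=2$, the one-dimensional estimate needs no $g'$.

For $m=2$, we must also bound $\Delta_yW$ in the negative norm of the slices. Write $W=W_0+W_1$, where $W_0$ is the finite-energy Dirichlet solution of $\Delta W_0=\operatorname{div}F$. Then $\|\nabla W_0\|\le\|F\|$ and $W_1$ is harmonic. In particular $|\Delta_yW_1|\lesssim|\nabla\partial_eW_1|$. By (H) on the slices and the interior estimate for harmonic functions,
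$$\int\|\Delta_yW_1\|_{-1,\Omega^t}^2\,dt\lesssim\|\delta\,\nabla\partial_eW_1\|^2\lesssim\|\partial_eW_1\|^2\lesssim(D+S_u+S_p)^2.$$

Integrating the squared slice estimates in $t$ now bounds $\nabla_y^{m+1}u$ and $\nabla_y^mp$ by the right side of (5.8). All other top-order derivatives in the coordinates $(y,t)$ contain $\partial_e$. This proves (5.8).

Finally, insert (5.6) and (5.4) into (5.8). Choose first $\Lambda$ large and then $\varepsilon_0$ small, and absorb the terms containing $N$. ∎

## 6. Proof of Theorem 3

Assume the theorem in dimension $n-1$, and fix $\varepsilon_0$ from Proposition 9. Call a ball *good* if it does not meet $\partial\Omega$, or if $|\partial_e\delta|\le\varepsilon_0$ on it for some unit vector $e$. Otherwise call it *bad*. Let
$$\rho(x)=\sup\{r:B(x,r)\text{ is good}\}.$$
If $\rho$ is infinite somewhere, Proposition 9 applies directly. Otherwise $\rho$ is $1$-Lipschitz, and it is positive because $\varphi$ is smooth. Let $Z$ be the support of $(u,p,g)$.

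**Step 1: a bad ball carries Gauss curvature.** Write $B'$ for balls in $\mathbb R^{n-1}$. If $B(x,r)$ is bad, then $\nabla\varphi(B'(x',r))$ lies in no slab of width $2\varepsilon_0$. By John's theorem, its closed convex hull contains a ball $B'(\xi_*,2\sigma)$ with $\sigma=\sigma(n,\varepsilon_0)>0$.

Taking the supremum of the tangent planes of $\varphi$ over $B'(x',r)$ gives
$$\varphi(y')-\varphi(x')\ge\xi_*\cdot(y'-x')+2\sigma|y'-x'|-2Lr.$$
So for $|\xi-\xi_*|<\sigma$, the function $\varphi(y')-\xi\cdot y'$ attains its minimum in $B'(x',C_0r)$, where $C_0=3L/\sigma$. By the area formula,
$$\int_{B'(x',C_0r)}\det\nabla^2\varphi\ge|B'_\sigma|,\qquad\text{whereas}\qquad\int_{\mathbb R^{n-1}}\det\nabla^2\varphi\le|B'_L|.\tag{6.1}$$

**Step 2: boundedly many centres.** For $x\in Z$, the ball $B(x,2\rho(x))$ is bad. Associate with $x$ the open disc $B'(x',2C_0\rho(x))$. Choose $x_1\in Z$ minimizing $\rho$, and discard all points whose discs meet the disc of $x_1$. Repeat on the remaining compact set. The chosen discs are disjoint, so by (6.1) the process stops after at most $(L/\sigma)^{n-1}$ steps.

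Put $\rho_i=\rho(x_i)$, and pick $z_i\in\partial\Omega\cap B(x_i,2\rho_i)$. Every $x$ is within $2\rho(x)$ of the Lipschitz graph $\partial\Omega$. Hence for each $x\in Z$ there is an $i$ with
$$\rho_i+|x-z_i|\lesssim\rho(x).\tag{6.2}$$
Proposition 8 applies with centre $z_i$, radius $4\rho_i$ and $\varepsilon=\varepsilon_0$. Denote the corresponding objects by $E_i,G_i,P_i,\Pi_i,\mathcal R_i$.

**Step 3: a covering.** Fix a small $c_1=c_1(L)>0$. By Vitali's lemma, there are finitely many balls $B^k=B(y_k,c_1\rho(y_k))$, with $y_k\in Z$, such that the balls $\frac12B^k$ cover $Z$ and the balls $\frac1{10}B^k$ are disjoint. Each $B^k$ is good. Since $\rho$ is Lipschitz, the larger balls $B(y_k,\rho(y_k)/2)$ have bounded overlap.

By (6.2), we can assign to each $k$ a pair $(i,R)$ such that $R\in\mathcal R_i$, $R$ is comparable to $\rho(y_k)$, and $B^k\subset B(z_i,R)$. By volume comparison, each pair is assigned boundedly many times.

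For $n=2$, put $\varepsilon_k=\min_{|e|=1}\sup_{B^k}|\partial_e\delta|$ if $B^k$ meets $\partial\Omega$. In all other cases put $\varepsilon_k=0$. Then $\varepsilon_k$ is at most the oscillation of $\varphi'$ on the projection of $B^k$. If $B^k$ meets $\partial\Omega$ and $c_1$ is small, the graph over this projection lies in $B(y_k,\rho(y_k)/2)$. These projections therefore have bounded overlap. Since $\varphi'$ is monotone and bounded,
$$\sum_k\varepsilon_k\lesssim1.\tag{6.3}$$

**Step 4: localization.** Fix $k$ and its pair $(i,R)$. Take $\chi\in C_c^\infty(B^k)$ with $\chi=1$ on $\frac12B^k$ and $|\nabla^j\chi|\lesssim R^{-j}$. Put $P=P_i(R)$ and
$$\tilde u=\chi u,\qquad\tilde p=\chi(p-P),\qquad b=P\chi.$$
Then
$$\tilde h=\chi h+u\cdot\nabla\chi+\theta b,\qquad\tilde W=\chi W+Y,\tag{6.4}$$
where $Y=2(\nabla u)\nabla\chi+u\Delta\chi+(1-\theta)(p-P)\nabla\chi$.

For $m=1$, take $\tilde g=\chi g$. This gives an admissible tuple, which is shifted if $n=2$. For $m=2$,
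$$\Delta\tilde W=\operatorname{div}\big(\chi F+2W\otimes\nabla\chi+\nabla Y\big)-F\nabla\chi-W\Delta\chi.\tag{6.5}$$
By (H), the last two terms are the divergence of a field with norm at most $CR\|F\nabla\chi+W\Delta\chi\|$.

Let $N(U)$ and $D(U)$ denote the quantities $N$ and $D$ of the original tuple, with integrals over $\Omega\cap U$. Poincaré's inequality on $\Omega\cap B(z_i,R)$ and (4.1) give
$$\tilde D\lesssim D(B^k)+E_i(R)+G_i(R).$$
In the shifted case, $\int_{\partial\Omega}|\tilde p|\lesssim R\|\nabla\tilde p\|$. So Proposition 9 applies with
$$\mathcal B\lesssim\varepsilon_k\theta P^2+\theta|P|\,\|\nabla\tilde p\|.$$
Absorbing the last factor and using (4.1), we obtain in all cases
$$N(\tfrac12B^k)^2\lesssim D(B^k)^2+E_i(R)^2+G_i(R)^2+\varepsilon_k\Pi_i(R).$$
Sum over $k$. Bounded overlap, (6.3), and Proposition 8 at the boundedly many centres $z_i$ give $N^2\lesssim D^2$. ∎

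## 7. Proofs of the main theorems

### Proof of Theorem 1

Scale $\Omega$ to diameter one. Testing (1.1) with $u$ gives $\|\nabla^mu\|\lesssim\|f\|_{1-m}$. Testing with the field that (B) associates with $p$ bounds $(1-\theta)\|\nabla^{m-1}p\|$. The identity $\theta p=\operatorname{div}u$ bounds the rest. Thus, uniformly in $\theta$,
$$\|u\|_m+\|p\|_{m-1}\lesssim\|f\|_{1-m}.\tag{7.1}$$
This gives uniqueness. For $\theta>0$, existence follows from the Lax–Milgram lemma.

Suppose first that $\theta>0$, $f\in C_c^\infty(\Omega)^n$ and $\Omega$ is smooth. By (S), the solution is smooth on $\overline\Omega$. Cover $\overline\Omega$ by boundedly many balls, in each of which $\Omega$ agrees with a rotated smooth epigraph in $\mathcal G_L$. The radii and $L$ depend only on a lower bound for the inradius. A local smooth convex graph extends to a global one by taking a regularized maximum with a steep smoothed cone.

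Localize by (6.4) and (6.5), with $P=0$ and $h=g=0$. Here $F=-f$ if $m=1$. If $m=2$, choose $F$ with $\operatorname{div}F=f$ and $\|F\|=\|f\|_{-1}$. All lower-order terms are bounded by (7.1), so Theorem 3 gives the asserted estimate.

For general $\Omega$, exhaust it by an increasing sequence of smooth convex domains $\Omega^j$ containing the support of $f$. The constants are uniform in $j$. By (7.1) and uniqueness, the solutions on $\Omega^j$, extended by zero, converge weakly to the solution on $\Omega$. The estimate passes to the limit on every compact subset of $\Omega$, and hence holds on $\Omega$.

Density removes the restriction on $f$. Finally, a weak limit as $\theta\to0$ gives existence and the estimate for $\theta=0$. ∎

### Proof of Theorem 2

Dividing by $\mu$, we may assume $\mu=1$. Put $\theta=1/(\lambda+2)$, $p=\theta^{-1}\operatorname{div}u$ and $p_0=\theta^{-1}\operatorname{div}u_0$. Theorem 1 with $m=1$ gives $\|u_0\|_2+\|p_0\|_1\lesssim\|f\|$, which is the first estimate. For $w\in H_0^2(\Omega)^n$,
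$$a_1(u,p;w)+\iota^2a_2(u,p;w)=(f,w)=a_1(u_0,p_0;w).\tag{7.2}$$

Write $|v|_\iota^2=\|v\|^2+\iota^2\|\nabla v\|^2$ and $\omega=\iota^{1/2}\|f\|$. Choose $\chi\in C_c^\infty(\Omega)$ equal to one outside the boundary strip of width $\iota$, with $|\nabla^j\chi|\lesssim\iota^{-j}$. By the trace and Poincaré inequalities, the $L^2$ norms of $\nabla u_0$, $p_0$ and $u_0/\iota$ on this strip are at most $C\omega$.

Fix $\psi\in C_c^\infty(\Omega)$ with integral one. Put $\hat u=\chi u_0$ and $\hat p=\chi p_0-\psi\int\chi p_0$. Then
$$\|\hat u-u_0\|_1+\iota\|\hat u\|_2+\|\hat p-p_0\|+\iota\|\hat p\|_1\lesssim\omega.$$
By (7.2), the pair $(v,q)=(u-\hat u,p-\hat p)$ satisfies
$$|a_1(v,q;w)+\iota^2a_2(v,q;w)|\lesssim\omega|\nabla w|_\iota,\qquad|\operatorname{div}v-\theta q|_\iota\lesssim\omega.$$

Choosing $w$ from (B) with $\operatorname{div}w=q$ gives $(1-\theta)|q|_\iota\lesssim|\nabla v|_\iota+\omega$. The second inequality gives the same bound for $\theta|q|_\iota$. Choosing $w=v$ gives $|\nabla v|_\iota^2\lesssim\omega(|\nabla v|_\iota+|q|_\iota)$. Hence $|\nabla v|_\iota+|q|_\iota\lesssim\omega$, and therefore
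$$\|u-u_0\|_1+\iota\|u\|_2+\|p-p_0\|+\iota\|p\|_1\lesssim\omega.$$

Finally, (7.2) reads $\iota^2a_2(u,p;w)=a_1(u_0-u,p_0-p;w)$. The right side has $H^{-1}$ norm at most $C\omega$. Theorem 1 with $m=2$ gives $\iota^2(\|u\|_3+\|p\|_2)\lesssim\omega$. Since $\lambda\theta\le1$, the stated estimates follow. ∎
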